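\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{assumption}[theorem]{Assumption}
\numberwithin{equation}{section}

\def\R{\mathbb R}
\def\C{\mathbb C}
\def\S{\mathbb S}
\def\e{{\rm e}}
\def\i{{\rm i}}
\def\d{{\rm d}}
\def\Re{{\rm Re}\,}
\def\Im{{\rm Im}\,}
\def\h{\mathfrak h}
\def\X{\mathcal X}
\def\cN{\mathcal N}
\def\cR{\mathcal R}
\def\one{\mathbf 1}

\begin{document}

\title{On three-body recombination of bosons with a large scattering length}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study zero-energy collisions of three identical bosons governed by
\[
-\Delta_x-\Delta_y+g\big(V(x_1)+V(x_2)+V(x_3)\big),
\]
when $g$ approaches a value at which the two-body scattering length $a$ diverges. We prove that the rate of recombination into a bound pair and a free particle equals, up to $o(a^4)$, the product of $a^4$ and an explicit periodic function of $\ln|a|$. This is the universal law which has been predicted from zero-range models and is used to detect the Efimov effect in cold gases.

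Both signs of $a$ are treated. The potential need not be radial, may have a van der Waals tail, and may support any finite number of deeply bound pairs. It enters the total rate only through one number $\kappa$ in the closed unit disc. This number is a boundary condition for a homogeneous operator, and $1-|\kappa|^2$ is the flux lost to the deeply bound pairs.
\end{abstract}

\tableofcontents

\section{Introduction}

After removal of the center of mass, three identical bosons in $\R^3$ are described by the operator
\begin{equation}\label{H}
H_g=-\Delta_x-\Delta_y+g\big(V(x_1)+V(x_2)+V(x_3)\big),
\end{equation}
where $x_1,x_2,x_3$ are the relative positions of the pairs. A collision can be inelastic even if the particles arrive with no kinetic energy: two of them bind, and the pair and the third particle fly apart. This process is called \emph{three-body recombination}. It limits the lifetime of cold atomic gases, and its dependence on the two-body scattering length $a$ gave the first experimental evidence for the Efimov effect \cite{Kr}, see also \cite{BH2,NE}.

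For large $|a|$ this dependence is expected to be universal. If $a>0$ there is a \emph{shallow} bound pair with energy close to $-a^{-2}$. For both signs of $a$ there may also be \emph{deep} pairs, whose energies stay away from $0$. The predicted rates of recombination into these states are
\begin{align}
\cR_{\rm deep}&\approx\frac{C_*}{2}\,\frac{\coth(\pi s_0)\sinh(2\eta_*)}{\sin^2\vartheta+\sinh^2\eta_*}\,a^4,&&a<0,\label{law1}\\
\cR_{\rm deep}&\approx\frac{C_*}{2}\,\frac{\coth(\pi s_0)\sinh(2\eta_*)}{\sin^2\vartheta+\sinh^2(\eta_*+\pi s_0)}\,a^4,&&a>0,\label{law2}\\
\cR_{\rm shallow}&\approx C_*\,\frac{\cos^2\vartheta+\sinh^2\eta_*}{\sin^2\vartheta+\sinh^2(\eta_*+\pi s_0)}\,a^4,&&a>0.\label{law3}
\end{align}
Here $s_0\approx1.00624$, $C_*=128\pi^2(4\pi-3\sqrt3)$ and $\vartheta=s_0\ln(|a|/a_*)$. Only $a_*$ and the \emph{inelasticity parameter} $\eta_*$ depend on $V$.

The aim of this paper is to derive \eqref{law1}--\eqref{law3} from the operator \eqref{H}. The precise statement is Theorem \ref{main}. We assume only that $V$ is bounded, decays faster than $|x|^{-5}$, and has a simple two-body resonance at zero energy. No assumption is made on the three-body spectrum. We prove that the scattering amplitudes exist, that the same two parameters appear on both sides of the resonance, and that the leading terms of the rates into the individual deep states are in fixed proportions.

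Our guide is the work of Derezi\'nski and Richard \cite{DR} on the expression $-\partial_x^2+(m^2-\frac14)x^{-2}$. There the homogeneity is broken by a boundary condition $x^{1/2+m}+\kappa x^{1/2-m}$ with an arbitrary \emph{complex} $\kappa$, dilations act by $\kappa\mapsto\e^{-2\tau m}\kappa$, and scattering quantities are computed as functions of the generator of dilations. The same structure appears here with $m=\i s_0$. For momenta $|a|^{-1}\ll|p|\ll1$ the Faddeev equation is almost homogeneous, and its solutions are combinations of $|p|^{\pm\i s_0}$. The region $|p|\gtrsim1$ imposes a boundary condition $\kappa$. Although $H_g$ is self-adjoint, this condition need not be, because flux can escape into the deep pairs. At the scale $|a|^{-1}$ it has become $\kappa|a|^{2\i s_0}$, and at that scale the equation can be solved by the Mellin transformation.

The formulas themselves are not new. The power $a^4$ was predicted in \cite{FRS}, and its periodic modulation in \cite{NM,EGB,BBH}. The parameter $\eta_*$ is due to Braaten and Hammer \cite{BH1}. The closed expressions come from exact solutions of the zero-range model by Petrov and in \cite{MOG,GME,HHP}. In particular, the difference equation of Section \ref{secIR} comes from this literature. In these works the zero-range model and its three-body boundary condition are postulated, or else the adiabatic approximation and numerical computations are used. What we add is a proof that the Schr\"odinger operator obeys these formulas.

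Let us compare this with the mathematical literature. Faddeev's theory \cite{Fa} concerns a fixed potential without two-body resonance, and gives no information as $|a|\to\infty$. Yafaev \cite{Ya}, Sobolev \cite{So} and Tamura \cite{Ta} work exactly at the resonance and count three-body eigenvalues. The extraction of a homogeneous operator from the Faddeev equation goes back to them. However, they exclude two-body bound states, so that there is no recombination. The zero-range operators of Minlos and Faddeev \cite{MF}, see \cite{Mi} for a detailed account, and their modifications in \cite{BCFT,FFT,BFT}, are self-adjoint models without deep pairs. We know of no earlier proof that the recombination rate of \eqref{H} has even the order $a^4$.

Some questions are not addressed. We do not compute $\kappa$. In particular, we give a criterion for $|\kappa|<1$ but do not verify it for a specific potential. If $|\kappa|=1$, then \eqref{law1} degenerates at $\sin\vartheta=0$, and we stay away from these points. Positive collision energies are not considered.

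\section{Three bosons near a resonance}

\subsection{Notation}

We write $\h$ for the space of even functions in $L^2(\R^3)$, $(\cdot|\cdot)$ for its scalar product, antilinear in the first argument, and $\langle\cdot|\cdot\rangle$ for the corresponding bilinear form.

The particles have mass $1$ and positions $r_1,r_2,r_3$. The Jacobi coordinates are $x=x_1=r_1-r_2$ and $y=y_1=(2r_3-r_1-r_2)/\sqrt3$, and
\[
x_{2,3}=-\tfrac12x\pm\tfrac{\sqrt3}2y,\qquad y_{2,3}=\mp\tfrac{\sqrt3}2x-\tfrac12y .
\]
A function on $\R^6$ is \emph{bosonic} if it is even in $x$ and invariant under $(x,y)\mapsto(x_2,y_2)$. The operator $H_g$ acts on bosonic functions.

We set
\[
\gamma(s):=\frac8{\sqrt3}\,\frac{\sin(\pi s/6)}{s\cos(\pi s/2)},\qquad\sigma(s):=1-\gamma(s).
\]
By Lemma \ref{zeros}, the only zeros of $\sigma$ with $|\Re s|\le1$ are two simple zeros $\pm\i s_0$, with $s_0>0$, and $\nu:=\frac{\d}{\d\tau}\sigma(\i\tau)|_{\tau=s_0}>0$. Note that $\sigma(0)=1-\frac{4\pi}{3\sqrt3}<0$ and $C_*=384\sqrt3\,\pi^2|\sigma(0)|$.

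\subsection{The two-body operator}

\begin{assumption}\label{ass}
$V$ is real, even and measurable, and $|V(x)|\le C(1+|x|)^{-5-\delta_0}$ for some $\delta_0>0$. The even solutions of $(-\Delta+V)\varphi=0$ which vanish at infinity are the multiples of one real function $\varphi$, and $\int V\varphi\ne0$.
\end{assumption}

We fix $\delta\in\,]0,\frac1{40}]$ such that $4\delta<\delta_0$ and $\sigma$ has no further zeros with $|\Re s|\le1+5\delta$. The coupling constant $g$ is always close to $1$, and constants do not depend on $g$ unless we say so.

Write $V=-vJv$, where $v=|V|^{1/2}$ and $J$ is even with values $\pm1$. On $\h$ we consider
\[
h_g:=-\Delta+gV,\qquad m_g(\lambda):=g^{-1}J-v(-\Delta+\lambda^2)^{-1}v .
\]
The last term is Hilbert--Schmidt and continuous for $\Re\lambda\ge0$. The resolvent equation gives
\begin{equation}\label{minv}
m_g(\lambda)^{-1}=gJ+g^2Jv(h_g+\lambda^2)^{-1}vJ .
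\end{equation}
The null space of $m_1(0)$ is spanned by $\phi:=Jv\varphi$. We normalize $\varphi$ by $\langle v|\phi\rangle=\sqrt{4\pi}$ and put $\Pi:=|\phi\rangle\langle\phi|$. The next lemma is a version of a well-known threshold expansion, compare \cite{JK}.

\begin{lemma}\label{two}
There exist $\lambda_*\in\,]0,1]$ and real numbers $\alpha=\alpha(g)$, with $\alpha(1)=0$ and $\lim_{g\to1}\alpha/(g-1)\in\,]0,\infty[$, such that
\begin{equation}\label{B}
m_g(\lambda)^{-1}=\frac{B_g(\lambda)}{\lambda-\alpha},\qquad B_g(\lambda)=\Pi+O(\lambda+|\alpha|),
\end{equation}
for $0\le\lambda\le\lambda_*$, $\lambda\ne\alpha$. The functions $B_g$ are Lipschitz, uniformly in $g$.
\end{lemma}

\begin{proof}
The function $v(x)|x-x'|v(x')$ is square integrable, so $m=m_g(\lambda)$ is $C^2$ in $(g,\lambda)$ up to $\lambda=0$. Let $P$ be the projection onto $\phi^\perp$. Near $(g,\lambda)=(1,0)$ the operator $m^\perp:=PmP$ is invertible on $\phi^\perp$. With $\tilde\phi:=\phi-(m^\perp)^{-1}Pm\phi$ and $d_g(\lambda):=\langle\phi|m\tilde\phi\rangle$, the Schur formula reads
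\[
m^{-1}=(m^\perp)^{-1}P+d_g(\lambda)^{-1}|\tilde\phi\rangle\langle\tilde\phi| .
\]
At $(1,0)$ one has $d=0$, $\partial_\lambda d=\langle v|\phi\rangle^2/4\pi=1$, and
\[
\partial_gd=-\langle\phi|J\phi\rangle=-\langle v\phi|(-\Delta)^{-1}v\phi\rangle<0 .
\]
For $g\ge1$ let $\alpha$ be the zero of $d_g$, and for $g<1$ let $\alpha:=-d_g(0)$. Then $d_g(\lambda)/(\lambda-\alpha)$ equals, respectively,
\[
\int_0^1d_g'\big(\alpha+\tau(\lambda-\alpha)\big)\d\tau\qquad\hbox{and}\qquad1+\frac1{\lambda+|\alpha|}\int_0^\lambda\big(d_g'(\tau)-1\big)\d\tau .
\]
Both expressions are uniformly Lipschitz and equal to $1+O(\lambda+|\alpha|)$.
\end{proof}

For $g\neq1$ the function $1+(-\Delta)^{-1}vm_g(0)^{-1}v$ is annihilated by $h_g$ and behaves like $1-a/|x|$ at infinity, where
\[
a:=-\frac1{4\pi}\langle v|m_g(0)^{-1}v\rangle=\frac{1+O(\alpha)}\alpha
\]
is the \emph{scattering length}.

The operator $h_1$ has a finite number $M\ge0$ of negative eigenvalues, counted with multiplicity. By analytic perturbation theory they continue to eigenvalues $-\lambda_j^2$ of $h_g$, $j=1,\dots,M$, with $\lambda_j>0$ and real orthonormal eigenfunctions $\varphi_j$ depending analytically on $g$. These are the deep pairs. By Lemma \ref{two}, $h_g$ has no other negative eigenvalue if $g<1$, and exactly one more if $g>1$. This is the shallow pair. It gets the index $j=0$, so that $\lambda_0=\alpha$. We put $\phi_j:=gJv\varphi_j$. By \eqref{minv}, the poles of $m_g(\lambda)^{-1}$ are given by the terms
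\begin{equation}\label{poles}
\frac{|\phi_j\rangle\langle\phi_j|}{\lambda^2-\lambda_j^2},\qquad\hbox{and in particular}\qquad|\phi_0\rangle\langle\phi_0|=2\alpha B_g(\alpha).
\end{equation}

\subsection{Recombination rates}

Three free particles at rest are described by the function $1$. The corresponding scattering state is the limit of $\Psi_\epsilon=-\i\epsilon(H_g-\i\epsilon)^{-1}1$ as $\epsilon\searrow0$. More precisely, for $\epsilon>0$ we set $\psi^0_\epsilon:=-(h_g-\i\epsilon)^{-1}gV\in H^2(\R^3)$ and
\begin{equation}\label{Psi}
\Psi_\epsilon:=1+\sum_i\psi_\epsilon^0(x_i)-(H_g-\i\epsilon)^{-1}\sum_{i\ne l}gV(x_i)\psi^0_\epsilon(x_l).
\end{equation}
The last sum belongs to $L^2(\R^6)$, and $(H_g-\i\epsilon)\Psi_\epsilon=-\i\epsilon$. The \emph{transition amplitude} into the pair $j$ is defined for $|p|=\lambda_j$ by the usual formula
\begin{equation}\label{T}
T_j(p):=\lim_{\epsilon\searrow0}\int\e^{-\i p\cdot y}\varphi_j(x)\,g\big(V(x_2)+V(x_3)\big)\Psi_\epsilon(x,y)\,\d x\,\d y .
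\end{equation}
It corresponds to the outgoing wave $-T_j\varphi_j(x)\e^{\i\lambda_j|y|}/4\pi|y|$. We multiply the flux of this wave by the number $3$ of pairs and by the Jacobian $(\sqrt3/2)^3$, and obtain the \emph{recombination rate}
\begin{equation}\label{rate}
\cR_j:=\frac{9\sqrt3}{64\pi^2}\,\lambda_j\int_{\S^2}|T_j(\lambda_j\omega)|^2\d\omega .
\end{equation}

We can now state the main result. Its proof is completed in Section \ref{secproof}. We use the abbreviation
\[
\Lambda:=1\quad\hbox{if }g<1,\qquad\Lambda:=\e^{-2\pi s_0}\quad\hbox{if }g>1.
\]

\begin{theorem}\label{main}
Let $V$ satisfy Assumption \ref{ass}. There exist $\kappa\in\C$ and $b_1,\dots,b_M\ge0$ with
\[
|\kappa|^2+b_1+\dots+b_M=1
\]
and with the following property. Put $\varsigma:=\kappa|a|^{2\i s_0}$, fix $\eta>0$, and consider those $g\ne1$ for which $|1-\Lambda\varsigma|\ge\eta$. If $g$ is close enough to $1$, then the limits \eqref{T} exist. As $g\to1$,
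\begin{align}
\cR_j&=C_*\,\frac{\Lambda\coth(\pi s_0)\,b_j}{|1-\Lambda\varsigma|^2}\,a^4+o(a^4),\qquad j=1,\dots,M,\label{main1}\\
\cR_0&=C_*\,\frac{\Lambda|1+\varsigma|^2}{|1-\Lambda\varsigma|^2}\,a^4+o(a^4),\qquad g>1.\label{main2}
\end{align}
\end{theorem}

For small $\eta$ the condition $|1-\Lambda\varsigma|\ge\eta$ is void if $g>1$ or if $|\kappa|<1$. If $\kappa\ne0$, write $\kappa=\e^{-2\eta_*}a_*^{-2\i s_0}$. Then the sum of \eqref{main1} over $j$ becomes \eqref{law1} or \eqref{law2}, and \eqref{main2} becomes \eqref{law3}. The value $\kappa=0$ corresponds to $\eta_*=\infty$.

\begin{corollary}
As $a\to+\infty$, the total rate satisfies
\[
a^{-4}\sum_{j=0}^M\cR_j=\frac{2C_*}{\e^{2\pi s_0}-1}\,\Re\frac{1+\varsigma}{1-\Lambda\varsigma}+o(1).
\]
The mean of the leading term over a period in $\ln a$ is $2C_*/(\e^{2\pi s_0}-1)\approx33.5$, for every potential.
\end{corollary}

\begin{proof}
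Add \eqref{main1} and \eqref{main2}, using $\coth(\pi s_0)=\frac{1+\Lambda}{1-\Lambda}$. The result is harmonic in $\varsigma$ for $|\varsigma|<\Lambda^{-1}$, so its mean over the circle $|\varsigma|=|\kappa|$ is its value at $0$.
\end{proof}

\section{The Faddeev equation}

\subsection{Derivation}\label{secder}

Let $g\ne1$ and $\epsilon>0$. Put $U:=gJv(x)\Psi_\epsilon$ and $\psi:=(-\Delta-\i\epsilon)^{-1}vU$. Since $\Psi_\epsilon$ is bosonic, we have, as tempered distributions,
\begin{equation}\label{LS}
\Psi_\epsilon=1+\psi(x_1,y_1)+\psi(x_2,y_2)+\psi(x_3,y_3).
\end{equation}
By \eqref{minv} and \eqref{Psi},
\[
U=u_\epsilon^0+\int\e^{\i p\cdot y}u_\epsilon(p)\d p,\qquad u^0_\epsilon:=m_g(\sqrt{-\i\epsilon})^{-1}v,\qquad u_\epsilon\in L^2(\R^3;\h).
\]
Write the sum of the last two terms of \eqref{LS} as $\int\e^{\i p\cdot y}\Phi_\epsilon(p)\d p$, and set $f_\epsilon:=v\Phi_\epsilon$. Multiplying \eqref{LS} by $v$ we find
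\[
m_g\big(\sqrt{p^2-\i\epsilon}\big)u_\epsilon(p)=f_\epsilon(p).
\]
To compute $\Phi_\epsilon$, expand $\psi(x_2,y_2)$ into the plane waves $\e^{\i(k\cdot x_2+q\cdot y_2)}$. For $k=(2p+q)/\sqrt3$ such a wave equals $\e^{\i p\cdot y}\e^{-\i(p+2q)\cdot x/\sqrt3}$, and $k^2+q^2=\frac43Q(p,q)$, where
\[
Q(p,q):=p^2+p\cdot q+q^2 .
\]
The term $\psi(x_3,y_3)$ is obtained by changing $x$ to $-x$. With $v_k(x):=v(x)\cos(k\cdot x)$ this gives
\begin{gather}
f_\epsilon(p)=K_\epsilon(p,0)u^0_\epsilon+\int K_\epsilon(p,q)\,m_g\big(\sqrt{q^2-\i\epsilon}\big)^{-1}f_\epsilon(q)\,\d q,\label{Fadeps}\\
K_\epsilon(p,q):=\frac1{2\sqrt3\,\pi^3}\,\frac{k(p,q)}{Q(p,q)-\frac34\i\epsilon},\qquad k(p,q):=\big|v_{\frac{p+2q}{\sqrt3}}\big\rangle\big\langle v_{\frac{2p+q}{\sqrt3}}\big| .\nonumber
\end{gather}
Since $(1+|x|)^{1+2\delta}v\in L^2$, the function $k$ and its gradient are bounded, and the gradient is uniformly $2\delta$-H\"older.

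We denote the integral in \eqref{Fadeps} by $N_{g,\epsilon}f_\epsilon$. For $\epsilon=0$ we write $K$ and $N_g$, and we allow $g=1$. Thus $N_gf=Ku$ with $u(q)=m_g(|q|)^{-1}f(q)$, where every pole is read as $(|q|-\lambda_j-\i0)^{-1}$. We abbreviate this to $u=m_g^{-1}f$. The kernel $K$ is real, and $K(q,p)$ is the transpose of $K(p,q)$.

\subsection{Uniform estimates}

Fix powers of two $r_*\le\lambda_*/2$ and $R\ge4$ with $R>4\lambda_j$ for all $j$. We assume $|\alpha|\le r_*/16$. For a function on the shell $A_r:=\{r/2\le|p|\le2r\}$ with values in a Banach space, put
\[
[f]_r:=\sup_{A_r}\|f\|+r^\delta\sup_{p\neq p'\in A_r}\frac{\|f(p)-f(p')\|}{|p-p'|^\delta}.
\]
Let $\X_\alpha$ be the space of $\h$-valued functions with finite norm
\[
\|f\|_\alpha:=\sup_{0<r\le R}\frac{r^2}{r+|\alpha|}[f]_r+\|f\|_{L^2(|p|>1)} .
\]
We say that $f_n\to f$ \emph{locally} if $[f_n-f]_r\to0$ for each $r\le R$ and $f_n\to f$ in $L^2(|p|>1)$. A locally convergent sequence which is bounded in $\X_0$ converges in $\X_\alpha$ for every fixed $\alpha\ne0$.

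Let $\chi$ be smooth, radial and supported in $A_1$, with $\sum_r\chi(q/r)=1$. Sums over $r$ always run over powers of two. The Plemelj--Privalov theorem and a scaling give
\begin{equation}\label{PP}
\Big\|\int\frac{\chi(q/r)\xi(q)}{|q|-\zeta}\,\d q\Big\|\le C\frac{r^3}{r+|\zeta|}[\xi]_r,\qquad\zeta\in\C,
\end{equation}
where a real $\zeta$ stands for $\zeta+\i0$. The integral is continuous for $\Im\zeta\ge0$.

For $f\in\X_\alpha$ we split $u=m_g^{-1}f$ into the pieces $u_r:=\chi(\cdot/r)u$, $r\le R$, and a remainder $u_\infty$ supported in $|q|\ge R$. Integrals against $u$ are defined as sums over these pieces. Apply \eqref{PP} together with \eqref{B} if $r\le r_*$, and together with \eqref{minv} and \eqref{poles} if $r>r_*$. For $\xi$ with values in the operators or functionals on $\h$ this yields
\begin{equation}\label{piece}
\Big\|\int\xi(q)u_r(q)\d q\Big\|\le Cr[\xi]_r\|f\|_\alpha,\qquad\|u_\infty\|_{L^2}\le C\|f\|_\alpha .
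\end{equation}

\begin{lemma}\label{est}
\begin{enumerate}
\item[(i)] One has $\|N_gf\|_0\le C\|f\|_\alpha$. On bounded sets $\|\nabla N_gf(p)\|\le C|p|^{-2}\|f\|_\alpha$, and $\nabla N_gf$ is locally $\delta$-H\"older on $\R^3\setminus\{0\}$.
\item[(ii)] Let $g_n\to1$ and let $\|f_n\|_{\alpha(g_n)}$ be bounded. Then $N_{g_n}f_n$ has a locally convergent subsequence. If $f_n\to f$ locally, then $N_{g_n}f_n\to N_1f$ locally.
\item[(iii)] Fix $g\ne1$. Then (i) holds for $N_{g,\epsilon}$, $0<\epsilon\le1$, with constants depending on $g$ but not on $\epsilon$. If $\epsilon_n\to0$, then (ii) holds with $N_{g,\epsilon_n}$, $N_g$, $\alpha(g)$ in place of $N_{g_n}$, $N_1$, $\alpha(g_n)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Let $\|f\|_\alpha\le1$. For $r\le R$ we have $[K(p,\cdot)]_r\le C(|p|+r)^{-2}$, and for bounded $p$ also $[\nabla_pK(p,\cdot)]_r\le C(|p|+r)^{-3}$. By \eqref{piece}, the pieces $u_r$ together contribute $O(\min(|p|^{-1},|p|^{-2}))$ to $N_gf(p)$, and $O(|p|^{-2})$ to its gradient for bounded $p$.

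For $|q|\ge R$ both $K$ and $\nabla_pK$ are $O(|q|^{-2})$, which is square integrable. Hence $Ku_\infty$ and its gradient are bounded. Moreover, the Schwarz inequality gives
\[
\|Ku_\infty(p)\|^2\le\frac C{1+|p|}\int\big|\big\langle v_{\frac{2p+q}{\sqrt3}}\big|u_\infty(q)\big\rangle\big|^2\d q .
\]
We integrate in $p$, using the Plancherel identity and the boundedness of $v$. Together with the previous bound this gives
\begin{equation}\label{tight}
\int_{|p|>1}|p|^{1/2}\|N_gf(p)\|^2\d p\le C .
\end{equation}

Finally, let $p,p'$ lie in a compact subset of $\R^3\setminus\{0\}$. The function $\nabla_pK(p,\cdot)-\nabla_pK(p',\cdot)$ is $O(|p-p'|^{2\delta}(1+|q|)^{-2})$ and uniformly $2\delta$-H\"older. Its norms $[\cdot]_r$ are therefore $O(|p-p'|^\delta)$, and \eqref{piece} gives the last assertion.

(ii) Let $P_l$ be finite rank projections on $\h$ which tend strongly to $1$. Then $(1-P_l)k(p,q)\to0$ in norm, uniformly on compact sets, with bounded Lipschitz constants. By \eqref{piece} and dominated convergence, $(1-P_l)N_{g_n}f_n(p)\to0$ uniformly in $n$. So the values at each $p\ne0$ form a precompact set. The first assertion now follows from (i), the Arzel\`a--Ascoli theorem and \eqref{tight}.

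If $f_n\to f$ locally, then the contribution of each piece to $N_{g_n}f_n(p)$ converges, by the continuity in \eqref{PP}. The sum over $r$ is dominated. Pointwise convergence and precompactness give local convergence.

(iii) Now $m_g(0)$ is invertible. After subtraction of the terms \eqref{poles}, the function $m_g(\lambda)^{-1}$ is bounded and uniformly continuous in the closed sector $|\arg\lambda|\le\pi/4$. The terms \eqref{poles} are covered by \eqref{PP} with $\zeta=\pm(\lambda_j^2+\i\epsilon)^{1/2}$. Thus \eqref{piece} holds uniformly in $\epsilon$. Since $K_\epsilon$ obeys the same bounds as $K$, the proofs above apply.
\end{proof}

\subsection{The limit $\epsilon\searrow0$}

It is convenient to normalize the source term of \eqref{Fadeps}. We put $c_*:=4/\sqrt{3\pi^3}$ and
\[
f^0_g(p):=-\frac\alpha{c_*}K(p,0)B_g(0)v .
\]
Then $K(\cdot,0)m_g(0)^{-1}v=c_*\alpha^{-2}f^0_g$ for $g\ne1$, and
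\begin{equation}\label{source}
[f_g^0]_r\le C\frac{|\alpha|}{r^2}\quad(r\le R),\qquad\|f^0_g(p)\|\le C\frac{|\alpha|}{p^2},\qquad\langle\phi|f_g^0(p)\rangle=-\frac\alpha{p^2}\big(1+O(|p|+|\alpha|)\big).
\end{equation}
We shall study the equation
\begin{equation}\label{Fad}
f=\theta f^0_g+N_gf,\qquad f\in\X_\alpha,\quad\theta\in\C,
\end{equation}
and the fluxes
\[
I_j(f):=\frac{\pi\lambda_j}2\int_{\S^2}|\langle\phi_j|f(\lambda_j\omega)\rangle|^2\d\omega .
\]

\begin{proposition}\label{LAP}
Let $g\ne1$ and suppose that $1-N_g$ is injective on $\X_\alpha$. Then \eqref{Fad} with $\theta=1$ has a solution $f$, the limits \eqref{T} exist, and
\[
\cR_j=96\sqrt3\,\alpha^{-4}I_j(f).
\]
\end{proposition}

\begin{proof}
For $\epsilon>0$ the function $f_\epsilon$ is square integrable. It is also bounded together with its gradient, because $u_\epsilon\in L^2$. Hence $f_\epsilon\in\X_\alpha$. The source term in \eqref{Fadeps} is bounded in $\X_\alpha$ and converges locally to $c_*\alpha^{-2}f_g^0$.

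Suppose that $\|f_\epsilon\|_\alpha\to\infty$ along a sequence $\epsilon\to0$. By Lemma \ref{est}(iii), a subsequence of $f_\epsilon/\|f_\epsilon\|_\alpha$ converges in $\X_\alpha$ to a unit vector annihilated by $1-N_g$, which is impossible. Thus $f_\epsilon$ stays bounded. By the same lemma and the injectivity, $f_\epsilon$ converges locally to $c_*\alpha^{-2}f$, where $f$ solves \eqref{Fad} with $\theta=1$.

By the definition of $\Phi_\epsilon$,
\[
(-\Delta_x+p^2-\i\epsilon)\Phi_\epsilon(p)=-(2\pi)^{-3}\int\e^{-\i p\cdot y}g\big(V(x_2)+V(x_3)\big)\Psi_\epsilon\,\d y .
\]
We pair this with $\varphi_j$ and use $(-\Delta+\lambda_j^2)\varphi_j=v\phi_j$. For $|p|=\lambda_j$ the integral in \eqref{T} is then equal to
\[
-(2\pi)^3\big(\langle\phi_j|f_\epsilon(p)\rangle-\i\epsilon\langle\varphi_j|\Phi_\epsilon(p)\rangle\big).
\]
The number $\langle\varphi_j|\Phi_\epsilon(p)\rangle$ is given by the right side of \eqref{Fadeps}, with the vector $|v_k\rangle$ replaced by the smooth function $\int\varphi_j(x)\cos(k\cdot x)\d x$. It stays bounded by \eqref{piece}. Therefore $T_j(p)=-(2\pi)^3c_*\alpha^{-2}\langle\phi_j|f(p)\rangle$, and it remains to insert this into \eqref{rate}.
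\end{proof}

\section{The homogeneous equation}

\subsection{The operator $S$}

For small momenta, $N_g$ will be compared with the operator
\[
(SG)(p):=\frac2{\sqrt3\,\pi^2}\int\frac{|p|\,G(q)}{Q(p,q)\,q^2}\,\d q,
\]
which commutes with dilations. We often write $p=\e^t\omega$ with $t\in\R$ and $\omega\in\S^2$. In these variables $S$ has the kernel
\begin{equation}\label{Sker}
\frac2{\sqrt3\,\pi^2}\,\frac1{2\cosh(t-t')+\omega\cdot\omega'} .
\end{equation}
It preserves both the radial functions and the functions with vanishing spherical means. We treat these classes separately.

Suppose first that the spherical means of $G$ vanish. Then we may subtract from \eqref{Sker} its value at $\omega\cdot\omega'=0$. For $c\ge2$,
\[
\int_{-1}^1\Big|\frac1{c+x}-\frac1c\Big|\d x=-\ln(1-c^{-2})\le\frac4{3c^2}.
\]
Hence $\sup_\omega|SG|\le S_\perp*\sup_\omega|G|$, where $S_\perp(t):=\frac4{3\sqrt3\,\pi}\cosh^{-2}t$. One has
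\begin{equation}\label{perp}
\int S_\perp(t)\e^{-bt}\d t=\frac{4b}{3\sqrt3\sin(\pi b/2)}<0.9\qquad\hbox{for }-1.1\le b\le1.1 .
\end{equation}
Thus, if $G$ is bounded, it is the sum of the Neumann series applied to $(1-S)G$. Any bound on $|(1-S)G|$ by a sum of exponentials $\e^{bt}$ with $|b|\le1.1$ then holds for $|G|$ too, up to a factor $10$.

On radial functions $S$ is the convolution with
\[
S_0(t):=\frac4{\sqrt3\,\pi}\ln\frac{2\cosh t+1}{2\cosh t-1},\qquad\int S_0(t)\e^{-st}\d t=\gamma(s),\quad|\Re s|<1 .
\]
The last formula follows by integrating $\int\frac{\e^{-st}\d t}{2\cosh t+2\cos\tau}=\frac{\pi\sin(s\tau)}{\sin\tau\sin(\pi s)}$ with respect to $2\cos\tau\in[-1,1]$. Set
\[
E(t):=\frac1{2\pi\i}\int_{\Re s=1/4}\Big(\frac1{\sigma(s)}-1\Big)\e^{st}\d s .
\]
The integrand decays exponentially. Moving the contour to $\Re s=1+5\delta$ and to $\Re s=-1$ we obtain, with some constants $e_\pm$,
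\begin{equation}\label{E}
|E(t)|\le C\min(1,\e^{(1+5\delta)t}),\qquad\Big|E(t)-\sum_\pm e_\pm\e^{\pm\i s_0t}\Big|\le C\min(1,\e^{-t}).
\end{equation}
If $G$ is radial and $\e^{-t/4}G\in L^1(\R)$, then the Laplace transformation on $\Re s=1/4$ shows that
\begin{equation}\label{inv}
G=D+E*D,\qquad D:=(1-S)G .
\end{equation}

\begin{lemma}\label{neck}
Let $0\le\varepsilon<1$ and $\Omega:=\{\varepsilon<|p|\le1\}$. Suppose that $G$ vanishes outside $\Omega$, that $|G|\le1$, and that $|(1-S)G|\le|p|^{1/2}+(\varepsilon/|p|)^{1/2}$ on $\Omega$. Then there exist $c_\pm$ with $|c_\pm|\le C$ such that
\[
\big|G(p)-c_+|p|^{\i s_0}-c_-|p|^{-\i s_0}\big|\le C\big(|p|^{1/2}+(\varepsilon/|p|)^{1/2}\big),\qquad p\in\Omega,
\]
where $C$ is an absolute constant.
\end{lemma}

\begin{proof}
Let first $\varepsilon=\e^\tau>0$. Since \eqref{Sker} is $O(\e^{-|t-t'|})$, we can write $(1-S)G=D'+D''$ with $|D'|\le C\e^{-|t|/2}$ and $|D''|\le C\e^{-|t-\tau|/2}$ for all real $t$. The part of $G$ with vanishing spherical means is estimated by \eqref{perp}. For the radial part we use \eqref{inv}. The first bound in \eqref{E} gives $E*D'=O(\e^{t/2})$. The second one shows that $E*D''$ is a combination of $\e^{\pm\i s_0t}$ with bounded coefficients, up to $O(\e^{-(t-\tau)/2})$.

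If $\varepsilon=0$, apply this result to $G\one_{|p|>\varepsilon'}$, which satisfies the assumptions up to a constant factor. Then let $\varepsilon'\to0$ along a sequence for which $c_\pm$ converge.
\end{proof}

\subsection{Small momenta}

Put $\chi_*:=\sum_{r\le r_*}\chi(\cdot/r)$. In the next statement $g=1$ is allowed.

\begin{proposition}\label{small}
Let $f$ solve \eqref{Fad} with $\|f\|_\alpha+|\theta|\le1$, and set
\[
G(p):=|p|\langle\phi|f(p)\rangle,\qquad F(p):=|p|\langle\phi|N_gf(p)\rangle .
\]
Then, for $|p|\le1$,
\begin{align}
|p|N_gf(p)&=\frac v{\sqrt{4\pi}}F(p)+O\big((|p|+|\alpha|)^{1/2}\big),\label{sm1}\\
F(p)&=S\Big(\frac{|q|\,\chi_*G}{|q|-\alpha-\i0}\Big)(p)+O\big((|p|+|\alpha|)^{1/2}\big).\label{sm2}
\end{align}
Moreover, there exist $c_\pm=O(1)$ such that for $|\alpha|<|p|\le1$
\begin{equation}\label{sm3}
G(p)=c_+|p|^{\i s_0}+c_-|p|^{-\i s_0}+O\big(|p|^{1/2}+(|\alpha|/|p|)^{1/2}\big).
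\end{equation}
\end{proposition}

\begin{proof}
The pieces $u_r$ with $r>r_*$ and $u_\infty$ contribute $O(|p|)$ to $|p|N_gf(p)$. In the other pieces we replace $k(p,q)B_g(|q|)$ by $k(0,0)\Pi=\sqrt{4\pi}\,|v\rangle\langle\phi|$. The difference has norm $[\cdot]_r$ of order $|p|+r+|\alpha|$. By \eqref{PP} the total error is at most
\[
C\sum_{r\le r_*}\frac{|p|\,r\,(|p|+r+|\alpha|)}{p^2+r^2}\le C(|p|+|\alpha|)^{1/2}.
\]
The main term is $v/\sqrt{4\pi}$ times the first term on the right of \eqref{sm2}. Pairing with $\phi$ gives \eqref{sm2}, and then \eqref{sm1}.

Let $\Omega=\{|\alpha|<|p|\le1\}$ and $p\in\Omega$. We compare the main term of \eqref{sm2} with $S(\one_\Omega G)(p)$. In both expressions the shells with $r\le8|\alpha|$ contribute $O(|\alpha|/|p|)$, and those with $r>r_*$ contribute $O(|p|)$. On each remaining shell the two contributions differ by $O(|\alpha||p|/(p^2+r^2))$. These differences sum to $O((|\alpha|/|p|)^{1/2})$. Finally, $G-F=O(|\alpha|/|p|)$ by \eqref{source}. Hence Lemma \ref{neck} applies to a fixed multiple of $\one_\Omega G$.
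\end{proof}

\section{The boundary condition}

In this section we study the equation at the resonance. Let
\[
\cN:=\{f\in\X_0\mid f=N_1f\}.
\]
By \eqref{sm3} with $\alpha=0$, every $f\in\cN$ determines two numbers $c_\pm(f)$, which depend linearly on $f$. We denote by $\cN_0$ the subspace on which both vanish.

\subsection{The parameter $\kappa$}

\begin{proposition}\label{flux}
For $f\in\cN$ one has
\[
2\pi\nu\big(|c_+(f)|^2-|c_-(f)|^2\big)=\sum_{j=1}^MI_j(f).
\]
\end{proposition}

\begin{proof}
Let $u=m_1^{-1}f$. For small $r$ put $u_<:=\one_{|p|<r}u$ and $u_>:=u-u_<$. Away from its poles $m_1(|p|)^{-1}$ is self-adjoint. Hence \eqref{poles} and the Sokhotski formula give
\[
\Im\int(f|u_>)\d p=\sum_jI_j(f).
\]
On the left we insert $f=Ku_>+Ku_<$. The integral $\int(Ku_>|u_>)\d p$ is real. Indeed, if $\i0$ is replaced by $\i\epsilon$ in the pole terms, then $u_>$ is square integrable and this follows from the symmetry of $K$. The limit $\epsilon\searrow0$ is justified as in Lemma \ref{est}.

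Since $\|u_<\|_{L^1}=O(r)$, the region $|p|>r_*$ contributes $O(r)$ to $\int(Ku_<|u_>)\d p$. Let $G_0:=c_+\e^{\i s_0t}+c_-\e^{-\i s_0t}$. For $|p|<r_*$ we have $p^2u(p)=\phi\,G_0(p)+O(|p|^{1/2})$. So for $|q|<r<|p|<r_*$
\[
\big(K(p,q)u(q)\big|u(p)\big)=\frac2{\sqrt3\,\pi^2}\,\frac{\overline{G_0(q)}G_0(p)+O(|p|^{1/2})}{Q(p,q)\,p^2q^2}.
\]
The error integrates to $O(r^{1/2})$. As $\Im\big(\overline{G_0(t')}G_0(t)\big)=(|c_+|^2-|c_-|^2)\sin s_0(t-t')$, the limit $r\to0$ yields
\[
\sum_jI_j(f)=4\pi\big(|c_+|^2-|c_-|^2\big)\int_0^\infty tS_0(t)\sin(s_0t)\,\d t .
\]
The last integral equals $\nu/2$.
\end{proof}

In particular $|c_-(f)|\le|c_+(f)|$, so the range of $(c_+,c_-)$ has dimension at most one. Let $\rho_+$ and $\rho_-=\overline{\rho_+}$ be the nonzero constants of Lemma \ref{Xi}. Then there exists $\kappa$ with $|\kappa|\le1$ such that
\begin{equation}\label{bc}
\frac{c_-(f)}{\rho_-}=\kappa\,\frac{c_+(f)}{\rho_+}\qquad\hbox{for all }f\in\cN .
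\end{equation}
This is the parameter of Theorem \ref{main}. If $\cN=\cN_0$ we provisionally put $\kappa=0$; we shall see in Section \ref{secproof} that this case does not occur. Hence $|\kappa|<1$ if and only if $I_j(f)\ne0$ for some $j$ and some $f\in\cN$.

\subsection{Decaying solutions}

The space $\cN_0$ may be nontrivial. The next two lemmas will show that it has no effect on the result.

\begin{lemma}\label{decay}
Let $f\in\cN_0$ and $w:=m_1^{-1}f$. Then $\langle\phi_j|f(p)\rangle=0$ for $|p|=\lambda_j$, and $w$ is a square integrable function with
\[
[w]_r\le Cr^{-1+2\delta},\qquad r\le R.
\]
Moreover $\overline f\in\cN_0$, and $\int(w|Jw)\d p>0$ unless $f=0$.
\end{lemma}

\begin{proof}
The first assertion follows from Proposition \ref{flux}. Since $\nabla f$ is locally $\delta$-H\"older, the poles of $m_1^{-1}$ are cancelled. Thus $w$ is locally $\delta$-H\"older on $\R^3\setminus\{0\}$, and it is square integrable at infinity. The prescription $\i0$ plays no role, so $\overline f\in\cN_0$.

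Let $G$ be as in Proposition \ref{small}, but extended by $0$ for $|p|>1$. By \eqref{sm3}, \eqref{sm1} and \eqref{B}, for $|p|\le1$ we have
\begin{equation}\label{w}
G=O(|p|^{1/2}),\qquad f=O(|p|^{-1/2}),\qquad w=\phi\,G/p^2+O(|p|^{-1/2}).
\end{equation}
For $|p|\le1$ the equation $f=Kw$ gives $(1-S)G(p)=|p|\,e(p)$, where
\[
e(p):=\frac1{2\sqrt3\,\pi^3}\int\frac{n(p,q)}{Q(p,q)}\d q,\qquad n(p,q):=\langle\phi|k(p,q)w(q)\rangle-\frac{4\pi G(q)}{q^2}.
\]
The region $|q|>1$ gives a Lipschitz contribution to $e$. For $|q|\le1$ we have, by \eqref{w},
\[
|n(0,q)|\le C|q|^{-1/2},\qquad|n(p,q)-n(0,q)|\le C|p||q|^{-3/2}.
\]
Also $|Q(p,q)^{-1}-q^{-2}|\le Cq^{-2}\min(1,|p|/|q|)$. It follows that $e(p)=e(0)+O(|p|^{1/2})$. Consequently,
\[
(1-S)G=e(0)\e^t+O\big(\e^{(1+4\delta)t}\big)\qquad\hbox{for all }t\in\R .
\]
Since $\sigma$ has a pole at $1$, one has $\e^t+E*\e^t=\e^t/\sigma(1)=0$. Thus \eqref{perp}, \eqref{E} and \eqref{inv} give $G=O(|p|^{1+4\delta})$, and hence $w=O(|p|^{-1+4\delta})$. For small $r$ the Lipschitz constant of $w$ on $A_r$ is $O(r^{-3})$, by Lemmas \ref{two} and \ref{est}. Interpolating between these two bounds we obtain the estimate of $[w]_r$.

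Finally, let $U:=\int\e^{\i p\cdot y}w(p)\d p\in L^2(\R^6)$ and $W:=\sum_i(vU)(x_i,y_i)$. The operator $v(x)(-\Delta)^{-1/2}$ is bounded on $L^2(\R^6)$ by Hardy's inequality. By the computation of Section \ref{secder}, the equation $m_1w=Kw$ means that $JU=v(-\Delta)^{-1}W$. As $W$ is bosonic,
\[
(U|JU)=\tfrac13\|(-\Delta)^{-1/2}W\|^2 .
\]
If this vanishes, then $W=0$, and hence $U=0$.
\end{proof}

\begin{lemma}\label{orth}
Let $g_n\to1$ with $g_n\ne1$, and let $f_n$ solve \eqref{Fad} with $g=g_n$ and $\theta=\theta_n\to0$. Suppose that $\|f_n\|_{\alpha(g_n)}$ is bounded and that $f_n\to f\in\cN_0$ locally. Then $f=0$.
\end{lemma}

\begin{proof}
Put $w=m_1^{-1}f$ and $u_n=m_{g_n}^{-1}f_n$. Since $m_{g_n}\overline w=\overline f+(g_n^{-1}-1)J\overline w$,
\[
\int\langle\overline w|f_n\rangle=\int\langle\overline f|u_n\rangle+(g_n^{-1}-1)\int\langle J\overline w|u_n\rangle .
\]
On the other hand, \eqref{Fad}, the symmetry of $K$ and $K\overline w=\overline f$ give
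\[
\int\langle\overline w|f_n\rangle=\theta_n\int\langle\overline w|f^0_{g_n}\rangle+\int\langle\overline f|u_n\rangle .
\]
The exchange of integrations is allowed. For the pieces with $r\le R$ this follows from \eqref{piece} and $\sum_rr\int\|w(p)\|(|p|+r)^{-2}\d p<\infty$. For the remaining piece it follows from the proof of \eqref{tight}.

By \eqref{source} and Lemma \ref{decay}, $\int\langle\overline w|f^0_{g_n}\rangle=O(|g_n-1|)$. Comparing the two identities we get $\int\langle J\overline w|u_n\rangle=O(\theta_n)$. The shell $A_r$ contributes $O(r[w]_r)=O(r^{2\delta})$ to this integral, uniformly in $n$. We can therefore pass to the limit piece by piece, and obtain $\int(w|Jw)=0$. By Lemma \ref{decay}, $f=0$.
\end{proof}

\section{The zero-range equation}\label{secIR}

At momenta of order $|\alpha|$, the limit of \eqref{Fad} will be the Skorniakov--Ter-Martirosian equation \cite{STM}, in the form
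\begin{equation}\label{IR}
F=S\Big(\frac{\theta\mu+\e^tF}{\e^t+\mu-\i0}\Big).
\end{equation}
Here $\mu=1$ corresponds to $g<1$ and $\Lambda=1$, while $\mu=-1$ corresponds to $g>1$ and $\Lambda=\e^{-2\pi s_0}$. We need to know \emph{all} its bounded solutions. They are expressed through the function $\Xi$ of Lemma \ref{Xi}.

\begin{proposition}\label{zr}
Let $F$ be a bounded Lipschitz function on $\R\times\S^2$ which satisfies \eqref{IR}. Then $F$ depends only on $t$, and there exists $\beta\in\C$ such that:
\begin{enumerate}
\item[(i)] As $t\to+\infty$, $F(t)=A_+\e^{\i s_0t}+A_-\e^{-\i s_0t}+o(1)$, where
\[
A_\pm=-\frac{\pi\rho_\pm}{\Xi(0)}\Lambda^{\pm1/2}\big(\beta\mp\i\theta\coth(\pi s_0)\big).
\]
\item[(ii)] If $\theta=\beta=0$, then $F=0$.
\item[(iii)] If $\mu=-1$, then $|F(0)-\theta|=\pi|\beta+\i\theta|/|\Xi(0)|$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let first $\mu=1$. Since $0<\e^t/(\e^t+1)<1$, the estimate \eqref{perp} with $b=0$ shows that $F$ is radial. Put
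\[
Z:=\frac{\e^t(F-\theta)}{\e^t+1},\qquad Y(s):=\int Z(t)\e^{-st}\d t,\quad0<\Re s<1 .
\]
Equation \eqref{IR} says that $F=\gamma(0)\theta+SZ$, or equivalently
\[
Z_1:=\e^{-t}Z+\sigma(0)\theta=-(1-S)Z .
\]
Thus the Laplace transform of $Z_1$ converges absolutely for $0<\Re s<1$ and equals $-\sigma(s)Y(s)$. For $-1<\Re s<0$ we have
\[
Y(s+1)=\int_{-\infty}^0Z_1\e^{-st}\d t+\frac{\sigma(0)\theta}s+\int_0^\infty Z\e^{-(s+1)t}\d t .
\]
The right side is meromorphic for $|\Re s|<1$, and for $\Re s>0$ it is the Laplace transform of $Z_1$. Hence $Y$ extends to $0<\Re s<2$ and satisfies
\begin{equation}\label{diff}
Y(s+1)=-\sigma(s)Y(s).
\end{equation}
Its only possible singularity is a simple pole at $1$ with residue $\sigma(0)\theta$. Away from this point it is bounded on closed substrips.

By Lemma \ref{Xi}, the function $Y(s)/\Xi(s)+\pi\theta\cot(\pi s)/\Xi(0)$ therefore extends to an entire function of period $1$ which is $O(\e^{\pi|\Im s|})$. Such a function is constant, so for some $\beta$
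\begin{equation}\label{Y}
Y(s)=-\frac\pi{\Xi(0)}\big(\theta\cot(\pi s)+\beta\big)\Xi(s).
\end{equation}
This continues $Y$ to $-1<\Re s<2$, and $\gamma Y=O(\e^{-4\pi|\Im s|/3})$ at infinity. Laplace inversion gives
\begin{equation}\label{Frep}
F(t)=\gamma(0)\theta+\frac1{2\pi\i}\int_{\Re s=1/2}\gamma(s)Y(s)\e^{st}\d s,
\end{equation}
and the right side is holomorphic for $|\Im t|<4\pi/3$. This proves (ii). Now move the contour to $\Re s=-1/2$. The residue at $0$ cancels $\gamma(0)\theta$. As $\gamma(\pm\i s_0)=1$, the residues at $\pm\i s_0$ give (i).

Let now $\mu=-1$. We use the familiar device of rotating the momentum contour. The kernel \eqref{Sker} is holomorphic and $O(\e^{-|\Re(t-t')|})$ for $|\Im(t-t')|\le\pi/4$. So \eqref{IR} extends $F$ to a bounded holomorphic function of $t$ for $|\Im t|\le\pi/4$. The contour passes below the pole $t'=0$, and the next pole below it is $-2\pi\i$. We can therefore move the contour to $\Im t'=-\pi/4$, which extends $F$ down to $\Im t=-\pi/2$. After four such steps we find that $F(t-\i\pi)$ is a bounded solution of \eqref{IR} with $\mu=1$. Hence $F(t)$ is given by the right side of \eqref{Frep} at the point $t+\i\pi$. This proves (i) and (ii).

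To prove (iii), put $\tilde Y(s):=\e^{\i\pi s}Y(s)$. By \eqref{diff}, $\gamma(s)\tilde Y(s)=\tilde Y(s)-\tilde Y(s+1)$. Thus
\[
F(0)-\theta=-\sigma(0)\theta+\frac1{2\pi\i}\int_{\Re s=1/2}\big(\tilde Y(s)-\tilde Y(s+1)\big)\d s .
\]
We apply the residue theorem to $\tilde Y$ on the rectangle $\frac12\le\Re s\le\frac32$, $|\Im s|\le L$, and let $L\to\infty$. The pole at $1$ cancels the term $-\sigma(0)\theta$, and the upper side gives no contribution. On the lower side $\cot(\pi s)\to\i$. By \eqref{Y} and \eqref{Xias}, $\tilde Y$ tends there to a constant of modulus $2\pi^2|\beta+\i\theta|/|\Xi(0)|$. Dividing by $2\pi$ we get (iii).
\end{proof}

\section{Proof of Theorem \ref{main}}\label{secproof}

We join the two limiting equations by a compactness argument of the kind used in gluing constructions for elliptic equations.

\subsection{Matching}\label{secmatch}

Consider a sequence $g_n\to1$, on one side of $1$, along which $|1-\Lambda\varsigma|\ge\eta$. Write $\alpha_n=\alpha(g_n)$ and $\mu=-\alpha_n/|\alpha_n|$. Let $f_n$ solve \eqref{Fad} with $g=g_n$ and $\theta=\theta_n$, and suppose that $\|f_n\|_{\alpha_n}+|\theta_n|$ is bounded. Let $G_n$, $F_n$ and $c_\pm^n$ be given by Proposition \ref{small}. After passing to a subsequence,
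\[
\theta_n\to\theta,\qquad c^n_\pm\to c_\pm,\qquad|\alpha_n|^{\i s_0}\to z .
\]
Since $a\alpha\to1$, the parameter $\varsigma$ tends to $\varsigma_\infty:=\kappa z^{-2}$, and $\Lambda\varsigma_\infty\ne1$.

By Lemma \ref{est} and \eqref{source}, we may assume that $f_n$ converges locally to some $f\in\cN$. Passing to the limit in \eqref{sm3} at fixed $p$ we see that $c_\pm(f)=c_\pm$.

By Lemma \ref{est}(i), the functions $F_n(|\alpha_n|\e^t\omega)$ are uniformly bounded and uniformly Lipschitz in $(t,\omega)$, as long as $|\alpha_n|\e^t\le1$. We may assume that they converge, in the $\delta$-H\"older norm on compact sets, to a bounded Lipschitz function $F$. By \eqref{source},
\begin{equation}\label{Glim}
G_n(|\alpha_n|\e^t\omega)\to\theta\mu\,\e^{-t}+F(t,\omega)
\end{equation}
in the same sense. We rescale \eqref{sm2} by $|\alpha_n|$. By \eqref{PP} the shell $A_r$ then contributes $O(|p|r/(p^2+r^2))$, uniformly in $n$. So we can pass to the limit, and $F$ solves \eqref{IR}.

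Let $\beta$ and $A_\pm$ be as in Proposition \ref{zr}. Rescaling \eqref{sm3} in the same way we find $A_\pm=c_\pm z^{\pm1}$. The boundary condition \eqref{bc} becomes
\[
\beta+\i\theta\coth(\pi s_0)=\Lambda\varsigma_\infty\big(\beta-\i\theta\coth(\pi s_0)\big),
\]
that is,
\begin{equation}\label{beta}
\beta-\i\theta\coth(\pi s_0)=-\frac{2\i\theta\coth(\pi s_0)}{1-\Lambda\varsigma_\infty}.
\end{equation}

\subsection{An a priori estimate}

\begin{lemma}\label{apriori}
There exists $C$ such that, for all $g\ne1$ close enough to $1$ with $|1-\Lambda\varsigma|\ge\eta$, every solution of \eqref{Fad} satisfies $\|f\|_\alpha\le C|\theta|$.
\end{lemma}

\begin{proof}
Otherwise there is a sequence as in Section \ref{secmatch} with $\|f_n\|_{\alpha_n}=1$ and $\theta=0$. By \eqref{beta}, $\beta=0$. Hence $F=0$ and $c_\pm=0$. Thus $f\in\cN_0$, and $f=0$ by Lemma \ref{orth}.

Let $L$ be large. The functions $F_n$ tend to $0$ uniformly for $|\alpha_n|/L\le|p|\le L|\alpha_n|$. By \eqref{sm3} they are $O(L^{-1/2})+o(1)$ for $L|\alpha_n|\le|p|\le1/L$. For $|p|\le|\alpha_n|/L$ they are bounded, while $|p|/(|p|+|\alpha_n|)\le1/L$. We use \eqref{sm1} in these three regions, and the local convergence $N_{g_n}f_n\to0$ for $|p|\ge1/L$. This gives
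\[
\limsup_{n\to\infty}\sup_{|p|\le2R}\frac{p^2}{|p|+|\alpha_n|}\|N_{g_n}f_n(p)\|\le CL^{-1/2}.
\]
As $L$ is arbitrary, the left side vanishes. Interpolation with the gradient bound of Lemma \ref{est}(i) gives the same conclusion for the H\"older seminorms. The $L^2$ norm over $|p|>1$ also tends to $0$. Hence $\|N_{g_n}f_n\|_{\alpha_n}\to0$. Since $\|\theta_nf^0_{g_n}\|_{\alpha_n}\to0$, this contradicts $\|f_n\|_{\alpha_n}=1$.
\end{proof}

\subsection{Computation of the rates}

By Lemma \ref{apriori}, $1-N_g$ is injective for the values of $g$ under consideration. By Proposition \ref{LAP} the amplitudes exist. We apply Section \ref{secmatch} to the solutions $f_n$ with $\theta_n=1$, which are bounded by Lemma \ref{apriori}. Every admissible sequence has a subsequence of the kind considered there, so it suffices to check \eqref{main1} and \eqref{main2} along such a subsequence.

From $|c_+|=|A_+|$, \eqref{beta} and \eqref{Xival} we obtain
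\begin{equation}\label{cplus}
2\pi\nu|c_+|^2=4\pi^2|\sigma(0)|\,\frac{\Lambda\coth(\pi s_0)}{|1-\Lambda\varsigma_\infty|^2}.
\end{equation}
In particular $c_+\ne0$. Admissible sequences exist, since we may take $g_n>1$ and $\eta$ small. Therefore $\cN/\cN_0$ has dimension exactly one. By the first assertion of Lemma \ref{decay}, the numbers
\[
b_j:=\frac{I_j(f)}{2\pi\nu|c_+(f)|^2},\qquad j=1,\dots,M,
\]
do not depend on $f\in\cN\setminus\cN_0$. By Proposition \ref{flux} their sum is $1-|\kappa|^2$. Local convergence gives $I_j(f_n)\to I_j(f)=2\pi\nu|c_+|^2b_j$. Together with \eqref{cplus}, Proposition \ref{LAP} and $a\alpha\to1$, this proves \eqref{main1}.

Finally, let $g_n>1$. By \eqref{poles}, \eqref{B} and \eqref{Glim},
\[
I_0(f_n)=\pi\alpha_n^2\int_{\S^2}\big(f_n(\alpha_n\omega)\big|B_{g_n}(\alpha_n)f_n(\alpha_n\omega)\big)\d\omega\ \to\ 4\pi^2|F(0)-1|^2 .
\]
Since $\coth(\pi s_0)=\frac{1+\Lambda}{1-\Lambda}$, formula \eqref{beta} gives
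\[
\beta+\i=-\frac{2\i\Lambda(1+\varsigma_\infty)}{(1-\Lambda)(1-\Lambda\varsigma_\infty)}.
\]
We use Proposition \ref{zr}(iii), \eqref{Xival} and $\sinh^2(\pi s_0)=(1-\Lambda)^2/4\Lambda$, and find
\[
|F(0)-1|^2=|\sigma(0)|\,\frac{\Lambda|1+\varsigma_\infty|^2}{|1-\Lambda\varsigma_\infty|^2}.
\]
By Proposition \ref{LAP} this proves \eqref{main2}.\qed

\appendix

\section{The functions $\sigma$ and $\Xi$}

\subsection{The function $\sigma$}

\begin{lemma}\label{zeros}
In the strip $|\Re s|\le1$, and also in a slightly wider one, $\sigma$ has exactly two zeros $\pm\i s_0$. They are simple, $s_0>0$, and $\nu>0$.
\end{lemma}

\begin{proof}
The product formulas for the sine and the cosine give
\[
\gamma(s)=\gamma(0)\prod_{l\ge1}\frac{1-s^2/(6l)^2}{1-s^2/(2l-1)^2},\qquad\gamma(0)=\frac{4\pi}{3\sqrt3}>1 .
\]
As a function of $s^2\in\,]-\infty,1[$, $\gamma$ is positive, has a positive logarithmic derivative, and tends to $0$ at $-\infty$. So it takes the value $1$ exactly once, at a negative point $-s_0^2$, and $\nu>0$.

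Let $0<\Re s\le1$ and $\Im s>0$. The angles $\tau_n:=-\arg(n^2-s^2)\in\,]0,\pi[$ decrease strictly with $n$. The sum $\sum_l\tau_{2l-1}$ is the continuous branch of $-\arg\cos(\pi s/2)$ which vanishes on the imaginary axis. It is at most $\pi/2$, because $\Re\cos(\pi s/2)\ge0$. Hence
\[
0<\arg\gamma(s)=\sum_l(\tau_{2l-1}-\tau_{6l})<\frac\pi2,
\]
and $\gamma(s)\ne1$. The other quadrants follow by symmetry, and $\pm1$ are poles. The strip can be widened because $\gamma(s)\to0$ as $|\Im s|\to\infty$.
\end{proof}

\subsection{The function $\Xi$}

\begin{lemma}\label{Xi}
There exists a meromorphic function $\Xi$ on $-1<\Re s<2$, without zeros, which satisfies $\Xi(s+1)=-\sigma(s)\Xi(s)$. Its only poles are simple poles at $\pm\i s_0$, and the residues $\rho_\pm$ are complex conjugate. There are real numbers $\tau_\pm$ such that, uniformly on closed substrips,
\begin{equation}\label{Xias}
\Xi(s)\sin(\pi s)\to-\pi\e^{\i\tau_\pm}\qquad\hbox{as }\Im s\to\pm\infty .
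\end{equation}
Moreover $\Xi(0)$ is real, and
\begin{equation}\label{Xival}
\frac{\pi^2}{\Xi(0)^2}=|\sigma(0)|\sinh^2(\pi s_0),\qquad\nu|\rho_\pm|^2=\frac\pi{\sinh(2\pi s_0)}.
\end{equation}
\end{lemma}

\begin{proof}
By Lemma \ref{zeros}, the function $\sigma(s)(s^2-1)/(s^2+s_0^2)$ is holomorphic and has no zeros for $|\Re s|<1$. It is even, and positive on $\i\R$. Let $\ell$ be its logarithm which is real on $\i\R$. Then $\ell(s)=O(|s|^{-2})$ at infinity. For $|c|<1$ and $c<\Re s<c+1$ put
\[
\Theta(s):=\frac1{2\i}\int_{\Re\zeta=c}\ell(\zeta)\cot\pi(\zeta-s)\,\d\zeta .
\]
By Cauchy's theorem this defines one holomorphic function on $-1<\Re s<2$. By the residue theorem, $\Theta(s+1)-\Theta(s)=\ell(s)$. Taking $c=0$ we see that $\Theta(1-s)=-\Theta(s)$ and $\Theta(\overline s)=\overline{\Theta(s)}$. By dominated convergence, $\Theta(s)\to\pm\frac\i2\int\ell(\i\tau)\d\tau$ as $\Im s\to\pm\infty$. We define
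\[
\Xi(s):=\frac{\Gamma(s+\i s_0)\Gamma(s-\i s_0)\Gamma(2-s)}{\Gamma(1+s)}\,\e^{\Theta(s)} .
\]
The difference equation and the statements about zeros and poles are immediate. Formula \eqref{Xias} follows from Stirling's formula and $\Gamma(2-s)\Gamma(s-1)=-\pi/\sin(\pi s)$. The reflection formula also gives
\[
\Xi(s)\Xi(1-s)=\frac{\pi^2}{\sin^2(\pi s)+\sinh^2(\pi s_0)}.
\]
For $s=\i\tau$ this reads
\[
-\sigma(\i\tau)|\Xi(\i\tau)|^2=\frac{\pi^2}{\sinh^2(\pi s_0)-\sinh^2(\pi\tau)}.
\]
Setting $\tau=0$ and letting $\tau\to s_0$ we obtain \eqref{Xival}.
\end{proof}

\end{document}
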